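\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Speh}{\mathrm{Speh}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\dd}{\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\tM}{\widetilde{\mathcal M}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\sI}{\mathsf I}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sN}{\mathsf N}
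\newcommand{\sZ}{\mathsf Z}

\title[The inner cohomology of $\GL(n)$]{Residual Eisenstein classes and the inner cohomology of $\GL(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The inner cohomology of an arithmetic group contains the cuspidal cohomology, and the difference comes from residues of Eisenstein series. We compute this difference for $\GL(n)$ over any number field, for all levels, degrees and algebraic coefficient systems over $\C$. We also determine which residual harmonic forms are exact. Over $\Q$, inner and cuspidal cohomology agree for all levels and coefficients precisely when $n$ is prime or $n=4$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Inner cohomology, the image of compactly supported cohomology in ordinary cohomology, is the topological substitute for cuspidal cohomology. It has an evident rational structure and it contains the cuspidal cohomology, but it can be larger. How much larger it is has been a basic question of Eisenstein cohomology since Harder's work on $\GL(2)$ \cite{Ha75,Ha87}. In this article we answer the question for $\GL(n)$, $n\geq 2$, over an arbitrary number field.

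\smallskip

Let $F$ have $r_1$ real and $r_2$ complex places. Let $S$ be the tower of locally symmetric spaces of $\GL_n/F$, and $\tM$ the local system given by an irreducible algebraic representation. Every inner class is represented by a square-integrable harmonic form. By M\oe glin and Waldspurger \cite{MW89}, the non-cuspidal harmonic forms come from the residual representations $\pi=\Speh(\tau,m)$, where $n=dm$, $m\geq 2$, and $\tau$ is cuspidal on $\GL_d/F$. Such a form may be exact, it may restrict non-trivially to the Borel--Serre boundary, or it may define a nonzero inner class. One has to decide which.

To describe the answer, attach to $\pi$ a set of \emph{blocks}. A complex place of $F$ carries $d$ complex blocks. A real place carries $\lfloor d/2\rfloor$ complex blocks and, if $d$ is odd, one real block. The number of blocks is
$$
t=r_1\lceil d/2\rceil+r_2d.
$$
Let $\Lambda$ be the graded-commutative $\C$-algebra on the following generators, subject only to the relations that each generator has square zero:
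\begin{itemize}
\item $t-1$ generators of degree $1$;
\item $y_{b,j}$ of degree $2j-1$, for each block $b$ and $2\leq j\leq m$, with $j$ odd if $b$ is real;
\item $e_b$ of degree $m$, for each real block $b$, if $m$ is even.
\end{itemize}
A \emph{monomial} is a product of distinct generators, and its \emph{complement} is the product of the remaining ones. Call a monomial \emph{essential} if it is divisible by one of
\begin{equation}\label{eq:essential}
y_{b,m},\qquad e_b\ \ (\text{if } m=2),\qquad e_b\,y_{b',m-1}\ \ (\text{if $m\geq 4$ is even}).
\end{equation}
Let $\Lambda_!$ be the span of the essential monomials whose complement is also essential. With $\delta\in\{0,1\}$ the parity of $d$, put
\begin{equation}\label{eq:shift}
q(\pi)=\frac{r_1(n^2+n-nm-\delta m)}{4}+\frac{r_2(n^2-nm)}{2},\qquad c=2^{(1-\delta)r_1}.
\end{equation}
We prove in Thm.\,\ref{thm:main} that
\begin{equation}\label{eq:main}
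H^\bullet_!(S,\tM)\ \cong\ H^\bullet_{\rm cusp}(S,\tM)\ \oplus\ \bigoplus_{\pi}\ \Lambda_!^{\bullet-q(\pi)}\otimes\C^c\otimes\pi_f ,
\end{equation}
where $\pi$ runs over the residual representations whose infinitesimal character is that of the dual of the coefficient system. The same theorem lists the exact harmonic forms. The space $\Lambda_!$ is nonzero precisely when $t\geq2$.

Three consequences are given in Sect.\,\ref{sec:main}. First, inner and cuspidal cohomology agree for all levels and coefficients exactly in the following cases: $F=\Q$ and $n$ is prime or equal to $4$; or $F$ is imaginary quadratic and $n$ is prime. Second, for congruence subgroups of $\SL_n(\Z)$, restriction to the boundary is injective in degrees at most $n^2/6$, and the constant $1/6$ is optimal. Third, $\SL_{33}(\Z)$ has nonzero inner cohomology with constant coefficients.

\smallskip

The case $n=2$ of \eqref{eq:main} is due to Harder. The closest earlier work is that of Franke \cite{Fr08}, who treated the trivial representation for all $n$ by means of the compact duals of Levi subgroups. The case $d=1$ of our theorem is essentially his, and the answer for general $d$ is modelled on it. For other residual representations, Rohlfs and Speh \cite{RS11} studied the lowest and the highest degree, and Grobner \cite{Gr13} proved injectivity in a range of low degrees. Clozel \cite{Cl90}, and Harder and Raghuram \cite{HR20}, separate the cuspidal part from the rest by Hecke operators. This leads to the strongly inner cohomology of \cite{HR20}, but does not compute what has been removed. We do not know of an earlier determination of the inner cohomology for general $d$ and $m$. We work in characteristic zero and say nothing about torsion.

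\smallskip

Here is an outline of the proof. Let $\sJ(\pi)$ be the space of classes in the $(\fg,K)$-cohomology of $\pi$ whose constant terms are trivial in the $(\fg,K)$-cohomology of the induced representations. We show that these are exactly the harmonic projections of compactly supported closed forms. One inclusion follows by duality from the exactness of the residues of Eisenstein series formed from closed forms (Sect.\,\ref{sec:residues}). For the other, we trivialize all the constant terms compatibly, and then truncate (Sect.\,\ref{sec:truncation}). The existence of compatible trivializations and the computation of $\sJ(\pi)$ are archimedean questions. In Sect.\,\ref{sec:local}, cohomological induction reduces them to the trivial representation of a product of groups $\GL_m(\R)$ and $\GL_m(\C)$, one for each block.

\medskip
\section{Preliminaries}

\subsection{Basic notations}
Let $G={\rm Res}_{F/\Q}\GL_n$ and let $\A$ be the adeles of $\Q$. Standard parabolic subgroups $P=M_PN_P$ are block upper triangular, and $\sigma_1\times\cdots\times\sigma_k$ denotes normalized induction from such a subgroup. Let $A_G\cong\R_{>0}$ be the identity component of the real points of the $\Q$-split centre. Put $G_\infty=G(\R)/A_G$. Let $K_\infty$ be its standard maximal compact subgroup, $K^\circ$ the identity component of $K_\infty$, and $\fg=\mathfrak k\oplus\fp$ the complexified Lie algebra of $G_\infty$. Metrics and Casimir operators are formed with ${\rm Tr}_{F/\Q}\,{\rm tr}(XY)$. Representations at infinity are understood as Harish-Chandra modules.

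Let $\mathbf K=K_\infty\GL_n(\widehat{\mathcal O}_F)$, and let $H_0:G(\A)\to\mathfrak a_0^G$ be the height function of the Iwasawa decomposition. The fundamental weights and the simple coroots are $\varpi_j$ and $\alpha_j^\vee$, for $1\leq j<n$.

\subsection{Sheaves and cohomology}
For a neat open compact subgroup $K_f$ put
$$
S_{K_f}=G(\Q)\backslash G(\A)/A_GK^\circ K_f.
$$
Let $\cM$ be an irreducible algebraic representation of $G\times\C$, twisted by the real power of $|\det|$ that makes $A_G$ act trivially. The twist does not change the local system $\tM$, and changes the Hecke action only by a character. We write $H^\bullet(S,\tM)$ for the limit over $K_f$, and
$$
H^\bullet_!(S,\tM)={\rm Im}\bigl(H^\bullet_c(S,\tM)\to H^\bullet(S,\tM)\bigr).
$$
This is also the kernel of restriction to the Borel--Serre boundary. The groups at any level, neat or not, are recovered by taking invariants.

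For a $(\fg,K_\infty)$-module $X$ we abbreviate
$$
C^\bullet(X)=\Hom_{K^\circ}(\wedge^\bullet\fp,X\otimes\cM),\qquad H^\bullet(X)=H^\bullet(\fg,K^\circ;X\otimes\cM).
$$
Differential forms are regarded as functions on $G(\A)$ with values in $\Hom(\wedge^\bullet\fp,\cM)$. Whenever we pass to a contragredient representation, $\cM$ is replaced by $\cM^\vee$. For admissible $X$, Poincar\'e duality pairs $H^\bullet(X)$ perfectly with $H^\bullet(X^\vee)$ \cite[Chap.\,I]{BW}.

\subsection{Harmonic forms}\label{sec:harmonic}
Fix an admissible scalar product on $\cM$, and let $\partial$ be the formal adjoint of $\dd$. We use four standard facts.
\begin{enumerate}
\item[(H1)] The Laplacian $\dd\partial+\partial\dd$ is the Casimir eigenvalue of $\cM$ minus the Casimir operator acting on the coefficients. If $X$ is irreducible, unitary, and has the infinitesimal character of $\cM^\vee$, then $\dd=\partial=0$ on $C^\bullet(X)$ \cite[II.2, II.3]{BW}.
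\item[(H2)] The space $\cH$ of square-integrable harmonic forms is finite-dimensional at each level. It equals $\bigoplus_\pi H^\bullet(\pi_\infty)\otimes\pi_f$, the sum being over the discrete spectrum of $G(\Q)A_G\backslash G(\A)$ \cite{BG83}. The $\pi_f$ in this sum are pairwise non-isomorphic \cite{JS81,MW89}.
\item[(H3)] A smooth closed square-integrable form is cohomologous to its orthogonal projection to $\cH$ \cite[\S32]{dR}.
\item[(H4)] The forms $\alpha$ for which $\alpha$ and $\dd\alpha$ are rapidly decreasing compute $H_c^\bullet$ \cite[Thm.\,5.2]{Bo81}.
\end{enumerate}
By (H4), a rapidly decreasing closed form has the same harmonic projection as some compactly supported closed form.

The harmonic projections of compactly supported closed forms make up a $G(\A_f)$-submodule of $\cH$, and so do the exact harmonic forms. By (H2) these two submodules have the shape
$$
\bigoplus_\pi\sI(\pi)\otimes\pi_f\qquad\text{and}\qquad\bigoplus_\pi\sZ(\pi)\otimes\pi_f,
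$$
for graded subspaces $\sI(\pi)$ and $\sZ(\pi)$ of $H^\bullet(\pi_\infty)$.

\begin{lemma}\label{lem:formal}
The space $\sI(\pi)$ is orthogonal to $\sZ(\pi^\vee)$ under Poincar\'e duality, and
$$
H^\bullet_!(S,\tM)\cong\bigoplus_\pi\ \frac{\sI(\pi)}{\sI(\pi)\cap\sZ(\pi)}\otimes\pi_f .
$$
If $\pi$ is cuspidal, then $\sI(\pi)=H^\bullet(\pi_\infty)$ and $\sZ(\pi)=0$.
\end{lemma}

\begin{proof}
Let $\omega$ be the harmonic projection of a compactly supported closed form $\alpha$, and let $\omega'$ be a square-integrable harmonic form with values in $\cM^\vee$. The Hodge star preserves harmonic forms, so $\int\omega\wedge\omega'=\int\alpha\wedge\omega'$. This vanishes if $\omega'$ is exact. The formula for $H_!^\bullet$ follows from (H3). Cusp forms are rapidly decreasing, which gives $\sI(\pi)$ in the cuspidal case; orthogonality then gives $\sZ(\pi)=0$.
\end{proof}

\medskip
\section{Residual representations and their constant terms}\label{sec:constant}

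\subsection{The residual spectrum}
We recall the results of Jacquet \cite{Ja84} and of M\oe glin and Waldspurger \cite{MW89}. Let $n=dm$. Let $\tau$ be a unitary cuspidal representation of $\GL_d/F$ with central character trivial on $\R_{>0}$, and put
$$
\nu=(\nu_1,\dots,\nu_m),\qquad \nu_i=i-\tfrac{m+1}{2}.
$$
The Eisenstein series attached to $\tau|\cdot|^{s_1}\times\cdots\times\tau|\cdot|^{s_m}$, multiplied by $\prod_j(s_j-s_{j+1}-1)$, are holomorphic near $-\nu$. Their values at $-\nu$ span an irreducible square-integrable representation $\Speh(\tau,m)$. Its only cuspidal component lies along the parabolic subgroup of type $(d,\dots,d)$, and belongs to $\tau|\cdot|^{\nu_1}\times\cdots\times\tau|\cdot|^{\nu_m}$. These representations exhaust the discrete spectrum, each occurring once.

From now on $\pi=\Speh(\tau,m)$ with $m\geq2$, and we assume that $\pi_\infty$ has the infinitesimal character of $\cM^\vee$. Otherwise $H^\bullet(\pi_\infty)=0$ by Wigner's lemma.

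\begin{lemma}\label{lem:type}
For an archimedean place $v$, the representation $\tau_v$ is tempered. It is the product of representations $\sigma_b$ indexed by the blocks over $v$, of the following kinds:
\begin{itemize}
\item a character $(z/\bar z)^{\kappa_b}$ of $\C^\times$ with $\kappa_b\in\frac12\Z$, if $v$ is complex;
\item the discrete series with parameter ${\rm Ind}_{W_\C}^{W_\R}(z/\bar z)^{\kappa_b}$, $\kappa_b>0$, if $v$ is real and $b$ is complex;
\item the trivial or the sign character of $\R^\times$, if $b$ is real.
\end{itemize}
At each embedding of $F$, any two entries of the infinitesimal character of $\tau_\infty$ differ by an integer of absolute value at least $m$.
\end{lemma}

\begin{proof}
At a given embedding, the entries of the infinitesimal character of $\pi_\infty$ are the numbers $\kappa+\nu_i$, where $\kappa$ runs over the entries for $\tau_\infty$. They are distinct real numbers with integral differences. This proves the last assertion.

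The representation $\tau_v$ is generic and unitary. It is therefore a product of unitary discrete series (including characters of $\GL_1$) and of complementary series $\sigma|\cdot|^s\times\sigma|\cdot|^{-s}$ with $0<s<1/2$ \cite{Vo86}. A complementary series would give two entries differing by $2s$, so none occurs. Since the entries are real, the factors are of the stated kinds. A character of $\R^\times$ contributes the entry $0$, so there is at most one such factor at $v$.
\end{proof}

\subsection{Constant terms}\label{sec:ct}
Put $\Sigma=\{1,\dots,m-1\}$. A subset $\Theta\subset\Sigma$ cuts $\{1,\dots,m\}$, after each $i\in\Theta$, into intervals of lengths $m_1,\dots,m_k$. Let $P_\Theta=M_\Theta N_\Theta$ be the standard parabolic subgroup of type $(dm_1,\dots,dm_k)$. Let $\nu_\Theta=(a_1,\dots,a_k)$, where $a_j$ is the mean of $\nu$ over the $j$-th interval. We realize
$$
\cA_\Theta=\Speh(\tau,m_1)|\cdot|^{a_1}\times\cdots\times\Speh(\tau,m_k)|\cdot|^{a_k}
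$$
as a space of automorphic forms on $N_\Theta(\A)M_\Theta(\Q)\backslash G(\A)$. Thus $\cA_\emptyset=\pi$.

For $\Theta\subset\Theta'$, the constant term along $P_{\Theta'}$ is an injection $\cA_\Theta\to\cA_{\Theta'}$. Indeed, an automorphic form is determined by its cuspidal components \cite[I.3.7]{MW95}, and here the only cuspidal exponent is $\nu$. By Langlands' criterion \cite[I.4.11]{MW95}, the constant term is square-integrable on $M_{\Theta'}$ modulo the centre. The classification above then places it in $\cA_{\Theta'}$. The constant term of $\cA_\Theta$ along any other standard parabolic subgroup contained in $P_\Theta$ is zero.

By Lem.\,\ref{lem:type} and the Langlands classification, the archimedean component
$$
X_\Sigma=\tau_\infty|\cdot|^{\nu_1}\times\cdots\times\tau_\infty|\cdot|^{\nu_m}
$$
of $\cA_\Sigma$ has a unique irreducible submodule, which must be $\pi_\infty$. The same holds for each factor of $M_\Theta$. Hence the image of $\cA_\Theta$ in $\cA_\Sigma$ is $X_\Theta\otimes W_\Theta$, where $X_\Theta\subset X_\Sigma$ is induced from this submodule on $M_\Theta$, and $W_\Theta\supset W_\emptyset=\pi_f$. In particular $X_\Theta\otimes\pi_f$ is a subspace of $\cA_\Theta$, and on these subspaces the constant terms are given by the inclusions $X_\Theta\subset X_{\Theta'}$.

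Let $\varepsilon_i$, $i\in\Sigma$, be symbols of degree one that anticommute with each other and with $\dd$. Let $\varepsilon_\Theta$ be their ordered product over $\Theta$. We form the total complex
\begin{equation}\label{eq:tot}
{\rm Tot}^\bullet=\bigoplus_{\Theta\subset\Sigma}\varepsilon_\Theta\, C^{\bullet-|\Theta|}(X_\Theta),\qquad D=\dd+\sum_{i\in\Sigma}\varepsilon_i,
\end{equation}
where multiplication by $\varepsilon_i$ includes the map $X_\Theta\subset X_{\Theta\cup\{i\}}$.

\subsection{The archimedean input}
For $i\in\Sigma$ write $X_i=X_{\{i\}}$. Its Hermitian dual $X_i^+$ is the archimedean component of
$$
\cA_i^+=\Speh(\tau,i)|\cdot|^{(m-i)/2}\times\Speh(\tau,m-i)|\cdot|^{-i/2}.
$$
Since $X_i$ has socle $\pi_\infty$, there is a nonzero map $X_i^+\to\pi_\infty$, unique up to a scalar. Define
$$
\sJ(\pi)=\bigcap_{i\in\Sigma}\ker\bigl(H^\bullet(\pi_\infty)\to H^\bullet(X_i)\bigr),\qquad
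\sN(\pi)=\sum_{i\in\Sigma}{\rm Im}\bigl(H^\bullet(X_i^+)\to H^\bullet(\pi_\infty)\bigr).
$$
The contragredient of $X_i^+$ is the module $X_i$ attached to $\pi^\vee$. Poincar\'e duality therefore gives
\begin{equation}\label{eq:NJ}
\sN(\pi)=\sJ(\pi^\vee)^\perp .
\end{equation}

Let $J\subset\Lambda$ be the span of the essential monomials. Multiplication into the top degree is a perfect pairing on $\Lambda$, under which a monomial pairs non-trivially only with its complement. So $J^\perp$ is spanned by the monomials whose complement is not essential. The following theorem is proved in Sect.\,\ref{sec:local}.

\begin{theorem}\label{thm:local}
\hfill
\begin{enumerate}
\item[(i)] There is an isomorphism $H^{\bullet+q(\pi)}(\pi_\infty)\cong\Lambda^\bullet\otimes\C^c$ that carries $\sJ(\pi)$ onto $J\otimes\C^c$ and $\sN(\pi)$ onto $J^\perp\otimes\C^c$.
\item[(ii)] For every $\omega\in\sJ(\pi)$ there is a cocycle $\sum_\Theta\varepsilon_\Theta\omega_\Theta$ of ${\rm Tot}^\bullet$ with $\omega_\emptyset=\omega$.
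\end{enumerate}
\end{theorem}

\medskip
\section{Exactness of residues}\label{sec:residues}

That the derivative of an Eisenstein form at a pole produces an exact residue goes back to Harder; see also \cite{RS11}. Combined with the Laplacian, this applies to every closed inducing form.

For $i\in\Sigma$ put $h_i=\varpi_{di}\circ H_0$. This function is left invariant under $P_{\{i\}}(\Q)$ and under the adelic upper unipotent matrices, and right invariant under $\mathbf K$. The coefficients of $\dd h_i$ are bounded, $K_\infty$-finite, and left invariant under $P_{\{i\}}(\A)$.

\begin{theorem}\label{thm:exact}
One has $\sN(\pi)\subset\sZ(\pi)$.
\end{theorem}

\begin{proof}
Fix $i\in\Sigma$. For $f\in\cA_i^+$ let $E(f,s)$ be the meromorphic continuation of
$$
\sum_{\gamma\in P_{\{i\}}(\Q)\backslash G(\Q)}(e^{sh_i}f)(\gamma g).
$$
In the construction of $\pi$, take the residues along the hyperplanes $s_j-s_{j+1}=1$ with $j\neq i$ first. This shows that $E(f,s)$ has at most a simple pole at $s=0$, and that the residue maps $\cA_i^+$ onto $\pi$. By the uniqueness of $X_i^+\to\pi_\infty$, the residue is the tensor product of that map with a surjection onto $\pi_f$. So it suffices to show that, for every cocycle $\eta\in C^q(\cA_i^+)$, the form $E_{-1}$ in the expansion
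$$
E(\eta,s)=s^{-1}E_{-1}+E_0+\cdots
$$
is exact.

Since $\eta$ is closed, $\dd E(\eta,s)=s\,E(\dd h_i\wedge\eta,s)$, and $\dd h_i\wedge\eta$ lies in $C^{q+1}(\cA_i^+)$. Thus $\dd E_0$ is itself a residue, and belongs to $C^{q+1}(\pi)$. By (H1), $\partial\dd E_0=0$.

Again by (H1), $(\dd\partial+\partial\dd)E(\eta,s)=\lambda(s)E(\eta,s)$ for a polynomial $\lambda$ with $\lambda(0)=0$. The inducing exponent is $(s_0+s)\varpi_{di}$ for some $s_0>0$. The Casimir eigenvalue is therefore a constant plus $(s_0+s)^2\|\varpi_{di}\|^2$, and $\lambda'(0)\neq0$. Comparing the coefficients of $s^0$ gives
$$
\lambda'(0)E_{-1}=\dd\partial E_0+\partial\dd E_0=\dd(\partial E_0).\qedhere
$$
\end{proof}

\medskip
\section{Truncation of harmonic forms}\label{sec:truncation}

We now turn cocycles of ${\rm Tot}^\bullet$ into rapidly decreasing closed forms. The construction is a smoothed version of Arthur's truncation, corrected by pseudo-Eisenstein forms of the kind used in \cite{RS11}.

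\subsection{Arthur's operator}\label{sec:arthur}
For a standard parabolic subgroup $Q$ and a sufficiently regular $T\in\mathfrak a_0^G$, put
$$
(\wedge^{T,Q}\varphi)(g)=\sum_{P\subset Q}(-1)^{\dim\mathfrak a_P^Q}\sum_{\gamma\in P(\Q)\backslash Q(\Q)}\widehat\tau_P^{\,Q}\bigl(H_0(\gamma g)-T\bigr)\,\varphi_P(\gamma g),
$$
where $\varphi_P$ is the constant term. The sums are locally finite \cite[Lem.\,5.1]{Ar78}. On $M_Q(\Q)\backslash M_Q(\A)^1$ the operator is an orthogonal projection for the $L^2$ inner product. It takes automorphic forms to rapidly decreasing functions, locally uniformly in $T$; see \cite[\S1]{Ar80} and \cite[I.2.13]{MW95}. On any given compact set, $\wedge^{T,G}\varphi=\varphi$ once $T$ is regular enough.

\subsection{A morphism of complexes}
Choose a smooth nondecreasing function $\chi$ on $\R$ that is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Put $\chi_i=\chi(h_i-\varpi_{di}(T))$. Let $\chi_\Theta$ be the product of the $\chi_i$, and $\beta_\Theta$ the ordered wedge product of the $\dd\chi_i$, over $i\in\Theta$. Let $\mathcal E_\Theta$ denote summation over $P_\Theta(\Q)\backslash G(\Q)$.

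Fix a nonzero vector of $\pi_f$, invariant under a neat $K_f\subset\mathbf K$, and use it to embed each $X_\Theta$ in $\cA_\Theta$ as in Sect.\,\ref{sec:ct}. For $\alpha\in C^\bullet(X_\Theta)$ define
\begin{equation}\label{eq:Psi}
\Psi^T(\varepsilon_\Theta\alpha)=\sum_{\Theta'\supset\Theta}(-1)^{|\Theta'|}\,\mathcal E_{\Theta'}\bigl(\chi_{\Theta'\setminus\Theta}\;\beta_\Theta\wedge\alpha_{P_{\Theta'}}\bigr).
\end{equation}
The form inside $\mathcal E_{\Theta'}$ vanishes unless $h_i>\varpi_{di}(T)$ for all $i\in\Theta'$. So the sums are locally finite, and \eqref{eq:Psi} is a smooth form on $S_{K_f}$.

\begin{lemma}\label{lem:chain}
One has $\dd\circ\Psi^T=\Psi^T\circ D$, and the forms \eqref{eq:Psi} are rapidly decreasing.
\end{lemma}

\begin{proof}
The derivative of $\chi_{\Theta'\setminus\Theta}\,\beta_\Theta\wedge\alpha_{P_{\Theta'}}$ is
$$
\sum_{i\in\Theta'\setminus\Theta}\chi_{\Theta'\setminus(\Theta\cup\{i\})}\,\dd\chi_i\wedge\beta_\Theta\wedge\alpha_{P_{\Theta'}}\ +\ (-1)^{|\Theta|}\chi_{\Theta'\setminus\Theta}\,\beta_\Theta\wedge(\dd\alpha)_{P_{\Theta'}}.
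$$
Summing over $\Theta'$ gives $\Psi^T\bigl(\sum_i\varepsilon_i\varepsilon_\Theta\alpha+(-1)^{|\Theta|}\varepsilon_\Theta\,\dd\alpha\bigr)$, which is the first assertion.

For the second, sum over $P_{\Theta'}(\Q)\backslash P_\Theta(\Q)$ first. Let $g$ lie in the support of $\beta_\Theta$. For $i\in\Theta$ put $u_i=h_i(g)-\varpi_{di}(T)\in[0,1]$, and for $i\in\Sigma\setminus\Theta$ let $u_i\in[0,1]$ be a variable. Put $T_u=T+\sum_iu_i\alpha_{di}^\vee$. For $\gamma\in P_\Theta(\Q)$, the vector $H_0(\gamma g)-T_u$ is killed by $\varpi_{di}$ for all $i\in\Theta$. Hence $\widehat\tau_{P_{\Theta'}}^{P_\Theta}$ takes the value $1$ on it exactly when $h_i(\gamma g)-\varpi_{di}(T)>u_i$ for all $i\in\Theta'\setminus\Theta$. Now $\chi(x)=\int_{u<x}\chi'(u)\,du$, and the constant terms along subgroups other than the $P_{\Theta'}$ vanish. We obtain
\begin{equation}\label{eq:average}
\Psi^T(\varepsilon_\Theta\alpha)=(-1)^{|\Theta|}\mathcal E_\Theta(\beta_\Theta\wedge\alpha^T),\qquad
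\alpha^T(g)=\int(\wedge^{T_u,P_\Theta}\alpha)(g)\prod_{i\notin\Theta}\chi'(u_i)\,du_i .
\end{equation}
The form $\beta_\Theta\wedge\alpha^T$ is left invariant under $N_\Theta(\A)M_\Theta(\Q)$. It has compact support in the direction of $\mathfrak a_{P_\Theta}^G$, and it decreases rapidly on $M_\Theta(\Q)\backslash M_\Theta(\A)^1\times\mathbf K$. So it decreases faster than every power of the height on $N_\Theta(\A)M_\Theta(\Q)A_G\backslash G(\A)$. The pseudo-Eisenstein series of such a function is rapidly decreasing, as in \cite[II.1.10]{MW95}.
\end{proof}

\subsection{The harmonic projection}

\begin{theorem}\label{thm:compact}
One has $\sJ(\pi)\subset\sI(\pi)$.
\end{theorem}

\begin{proof}
Let $\omega\in\sJ(\pi)$ have degree $q$. Extend it to a cocycle $\sum\varepsilon_\Theta\omega_\Theta$ by Thm.\,\ref{thm:local}(ii), and put $\Omega^T=\Psi^T(\sum\varepsilon_\Theta\omega_\Theta)$. By Lem.\,\ref{lem:chain}, this form is closed and rapidly decreasing. So the $\pi$-component of its harmonic projection lies in the finite-dimensional space $\sI(\pi)\otimes\pi_f^{K_f}$. It suffices to prove that
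\begin{equation}\label{eq:limit}
\langle\Omega^T,\omega'\rangle\longrightarrow\langle\omega,\omega'\rangle\qquad\text{for all }\omega'\in C^q(\pi),
\end{equation}
as $T$ goes to infinity along a ray in the open positive chamber. We treat the terms \eqref{eq:average} separately.

For $\Theta=\emptyset$, the form $\omega^T$ is an average of orthogonal projections of $\omega$, so $\|\omega^T\|\leq\|\omega\|$. It agrees with $\omega$ on any given compact set when $T$ is large. Hence $\omega^T\to\omega$ in $L^2$.

For $\Theta\neq\emptyset$, rapid decrease allows us to unfold the inner product to
$$
\pm\int_{N_\Theta(\A)M_\Theta(\Q)A_G\backslash G(\A)}\bigl\langle\beta_\Theta\wedge\omega_\Theta^T,\ \omega'_{P_\Theta}\bigr\rangle\,dg .
$$
Both $\omega_\Theta$ and $\omega'_{P_\Theta}$ have coefficients in $\cA_\Theta$. They are square-integrable on $M_\Theta(\Q)\backslash M_\Theta(\A)^1\times\mathbf K$, and they transform under the split centre by $e^{\rho_{P_\Theta}+\nu_\Theta}$. Truncation does not increase the $L^2$ norm. The measure contributes $e^{-2\rho_{P_\Theta}}$, and $\beta_\Theta$ confines the central variable to within a bounded distance of the projection of $T$. By Cauchy--Schwarz the integral is $O(e^{2\nu_\Theta(T)})$. The entries of $\nu_\Theta$ are strictly increasing, so $\nu_\Theta$ is a combination of the $\varpi_{di}$, $i\in\Theta$, with negative coefficients. The integral therefore tends to $0$, which proves \eqref{eq:limit}.
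\end{proof}

\medskip
\section{The main theorems on inner cohomology}\label{sec:main}

\subsection{Summary of notations}
The number field $F$, the integer $n\geq2$ and the coefficient system $\cM$ are arbitrary. Let $\pi=\Speh(\tau,m)$, $m\geq2$, be a residual representation with the infinitesimal character of $\cM^\vee$. To it are attached the number $t$ of blocks, the algebra $\Lambda$, the essential monomials \eqref{eq:essential}, the subspace $\Lambda_!$, and the integers $q(\pi)$ and $c$ of \eqref{eq:shift}. Thm.\,\ref{thm:local} identifies the harmonic forms belonging to $\pi$ with $\Lambda^{\bullet-q(\pi)}\otimes\C^c\otimes\pi_f$.

\subsection{The main result}

\begin{theorem}\label{thm:main}
Let $\pi$ be as above.
\begin{enumerate}
\item[(i)] The harmonic forms belonging to $\pi$ that are projections of compactly supported closed forms make up $J\otimes\C^c\otimes\pi_f$, where $J$ is spanned by the essential monomials.
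\item[(ii)] The kernel of $\Lambda^{\bullet-q(\pi)}\otimes\C^c\otimes\pi_f\to H^\bullet(S,\tM)$ is $J^\perp\otimes\C^c\otimes\pi_f$, where $J^\perp$ is spanned by the monomials whose complement is not essential.
\item[(iii)] The isomorphism \eqref{eq:main} of $G(\A_f)$-modules holds.
\item[(iv)] The representation $\pi_f$ occurs in $H^\bullet_!(S,\tM)$ if and only if $t\geq2$. Thus it occurs unless $F=\Q$ and $d\leq2$, or $F$ is imaginary quadratic and $d=1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Thm.\,\ref{thm:compact}, Lem.\,\ref{lem:formal}, Thm.\,\ref{thm:exact} for $\pi^\vee$, and \eqref{eq:NJ}, in this order:
$$
\sJ(\pi)\ \subset\ \sI(\pi)\ \subset\ \sZ(\pi^\vee)^\perp\ \subset\ \sN(\pi^\vee)^\perp\ =\ \sJ(\pi).
$$
All the inclusions are equalities. The same holds with $\pi$ and $\pi^\vee$ exchanged, so $\sI(\pi)=\sJ(\pi)$ and $\sZ(\pi)=\sN(\pi)$. Thm.\,\ref{thm:local}(i) now gives (i) and (ii). Since $J=\Lambda_!\oplus(J\cap J^\perp)$, Lem.\,\ref{lem:formal} gives (iii).

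The space $\Lambda_!$ is nonzero exactly when two of the monomials \eqref{eq:essential} have no generator in common. Each block $b$ supplies one such monomial made of its own generators, namely $y_{b,m}$, $e_b$ or $e_by_{b,m-1}$. If there is only one block, this is the only monomial in \eqref{eq:essential}. This proves (iv).
\end{proof}

\subsection{Comparison with cuspidal cohomology}
We need a supply of representations. Let $f$ be a cuspidal eigenform of level one and weight $k$. By Newton and Thorne \cite{NT21}, ${\rm Sym}^{d-1}f$ defines an everywhere unramified unitary cuspidal representation $\tau$ of $\GL_d/\Q$. Its infinitesimal character has the entries $(k-1)(j-\frac{d+1}{2})$, $1\leq j\leq d$. If $k-1\geq m$, then $\Speh(\tau,m)$ has the infinitesimal character of some $\cM^\vee$. The same is true after base change to an imaginary quadratic field. The base change is cuspidal by \cite{AC89}, because $\tau$ has no ramified self-twist.

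\begin{corollary}\label{cor:equal}
One has $H_!^\bullet(S,\tM)=H^\bullet_{\rm cusp}(S,\tM)$ for every $\cM$ if and only if either $F=\Q$ and $n$ is prime or equal to $4$, or $F$ is imaginary quadratic and $n$ is prime.
\end{corollary}

\begin{proof}
In the listed cases every factorization $n=dm$ with $m\geq2$ has $t=1$. Conversely, if $F$ has at least two archimedean places, the trivial representation has $t\geq2$. If $F=\Q$ and $n\neq4$ is composite, write $n=dm$ with $d\geq3$ and $m\geq2$. If $F$ is imaginary quadratic and $n$ is composite, write $n=dm$ with $d,m\geq2$. In both cases $t\geq2$, and the representations just constructed contribute by Thm.\,\ref{thm:main}(iv).
\end{proof}

\begin{corollary}\label{cor:range}
Let $F=\Q$. For every level and every $\cM$, restriction to the Borel--Serre boundary is injective on $H^q$ for $q\leq n^2/6$. If $n=3m$ with $m\geq3$, it fails to be injective in degree $(n^2+5n)/6-1$ for some $\cM$.
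\end{corollary}

\begin{proof}
Cuspidal cohomology vanishes below degree $\lfloor n^2/4\rfloor$ \cite[Lem.\,3.14]{Cl90}, and this number exceeds $n^2/6$. A residual representation that contributes has $d\geq3$, so $m\leq n/3$ and $q(\pi)>n^2/6$. For the second assertion take $d=3$. Then $q(\pi)=(3m^2+m)/2$, and the generator $y_{b,m}$ of the complex block lies in $\Lambda_!$ and has degree $2m-1$.
\end{proof}

\subsection{An example of level one}
Take $F=\Q$, $\tau={\rm Sym}^{d-1}f$ with $d\geq3$, and $m=k-1$. Then $\Speh(\tau,m)$ is unramified and has the infinitesimal character of the trivial representation. Hence
$$
H^\bullet_!\bigl(\SL_{d(k-1)}(\Z),\Q\bigr)\neq0
$$
whenever $d\geq3$ and there is a cusp form of level one and weight $k$.

For Ramanujan's $\Delta$ and $d=3$ we have $n=33$, $m=11$, $t=2$, $c=1$ and $q(\pi)=187$. The algebra $\Lambda$ has $16$ generators, and $\Lambda_!$ is spanned by the monomials containing exactly one of the two generators of degree $21$. This gives a subspace of dimension $2^{15}$ of $H^\bullet_!(\SL_{33}(\Z),\C)$, lying in degrees $208$ to $352$. In particular
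$$
\dim H^{208}_!\bigl(\SL_{33}(\Z),\Q\bigr)\geq2 .
$$
For comparison, the cuspidal classes of level one with constant coefficients constructed by Boxer, Calegari and Gee \cite{BCG} occur for $n=79$, $105$ and $106$.

\medskip
\section{An archimedean calculation}\label{sec:local}

It remains to prove Thm.\,\ref{thm:local}. For a block $b$, let $L_b$ be $\GL_m(\R)$ or $\GL_m(\C)$ according as $b$ is real or complex. Embed $\prod_bL_b$ block-diagonally in $G(\R)$, using $\GL_m(\C)\subset\GL_{2m}(\R)$ at the real places. Put $L=(\prod_bL_b)/A_G$ and $K_L=L\cap K_\infty$, and let $\fl$ be the complexified Lie algebra of $L$.

For $\Theta\subset\Sigma$, let $Q_\Theta\subset L$ be the standard parabolic subgroup which has type $(m_1,\dots,m_k)$ in every factor, and let $L_\Theta$ be its standard Levi subgroup. Let $Y_\Theta$ be the module of $K_L$-finite functions on $Q_\Theta\backslash L$. Thus $Y_\emptyset=\C$, and $Y_\Theta\subset Y_{\Theta'}$ for $\Theta\subset\Theta'$. We first prove the theorem for the system $(Y_\Theta)$, and then transport it to $(X_\Theta)$.

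\subsection{Invariant forms}\label{sec:invariant}
The computation in this subsection is Franke's \cite{Fr08}, in a form that suits our purpose. The cohomology $H^\bullet(\fl,K_L^\circ;\C)$ is the algebra of invariant forms on the symmetric space of $L$. By the known cohomology of ${\rm U}(m)$ and ${\rm U}(m)/{\rm SO}(m)$, this algebra is $\Lambda$. The generators of degree one are combinations of the forms $\dd\log|\det_b|$. The generator $y_{b,j}$ is the alternation of ${\rm tr}(X_1\cdots X_{2j-1})$ on the factor $b$, and $e_b$ is the Euler form.

Let $\Lambda_\Theta=C^\bullet({\rm Lie}\,L_\Theta,K_L^\circ\cap L_\Theta;\C)$. Its differential is zero because the pair is symmetric. Evaluation at the identity, followed by restriction, gives
\begin{equation}\label{eq:qis}
C^\bullet(\fl,K_L^\circ;Y_\Theta)\ \cong\ C^\bullet({\rm Lie}\,Q_\Theta,K_L^\circ\cap L_\Theta;\C)\ \longrightarrow\ \Lambda_\Theta .
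\end{equation}
The first map is Frobenius reciprocity \cite[III.2]{BW}. The second is a quasi-isomorphism. To see this, decompose the middle complex under a central element of ${\rm Lie}\,L_\Theta$ with positive eigenvalues on the nilradical. The part of weight zero is $\Lambda_\Theta$, and the other parts are acyclic by Cartan's formula. The maps \eqref{eq:qis} turn the inclusions $Y_\Theta\subset Y_{\Theta'}$ into the restrictions $\Lambda_\Theta\to\Lambda_{\Theta'}$, at the level of complexes.

\begin{lemma}\label{lem:kernel}
The intersection of the kernels of the maps $\Lambda\to\Lambda_{\{i\}}$, $i\in\Sigma$, is $J$.
\end{lemma}

\begin{proof}
Denote by primes and double primes the generators for $\GL_i$ and $\GL_{m-i}$. Restriction is injective in degree one. It sends $y_{b,j}$ to $y'_{b,j}+y''_{b,j}$, where a term is zero if $j$ exceeds the size of the factor. It sends $e_b$ to $e_b'e_b''$ if $i$ is even, and to $0$ if $i$ is odd. The monomials in the nonzero images are linearly independent. So the kernel is the ideal generated by the $y_{b,j}$ with $j>\max(i,m-i)$ and, if $i$ is odd, by the $e_b$.

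If $m$ is odd or $m=2$, the kernel for $i=1$ is contained in all the others, and it equals $J$. If $m\geq4$ is even, every kernel contains the one for $i=1$ or the one for $i=2$. The intersection is then
$$
(y_{b,m},\,e_b)_b\ \cap\ (y_{b,m},\,y_{b,m-1})_b\ =\ (y_{b,m},\ e_by_{b',m-1})_{b,b'}\ =\ J.\qedhere
$$
\end{proof}

Let $Y^\bullet$ be the complex $\bigoplus_\Theta\varepsilon_\Theta Y_\Theta$ with differential $\sum_i\varepsilon_i$. It maps onto $Y_\emptyset=\C$. Let $Y_i^+\to\C$ be the Hermitian dual of the inclusion $\C\subset Y_{\{i\}}$.

\begin{lemma}\label{lem:Y}
The image of the hypercohomology $\mathbb H^\bullet(\fl,K_L^\circ;Y^\bullet)$ in $\Lambda$ is $J$. The sum of the images of the $H^\bullet(\fl,K_L^\circ;Y_i^+)$ in $\Lambda$ is $J^\perp$.
\end{lemma}

\begin{proof}
By \eqref{eq:qis}, the hypercohomology is computed by $\bigoplus\varepsilon_\Theta\Lambda_\Theta$ with the differential $\sum\varepsilon_i$ alone. By Lem.\,\ref{lem:kernel}, the $\emptyset$-component of a cocycle lies in $J$, and every element of $J$ is a cocycle by itself. This proves the first assertion. The module $Y_{\{i\}}$ is stable under complex conjugation, so $Y_i^+$ is also its contragredient. The second assertion is therefore the Poincar\'e dual of Lem.\,\ref{lem:kernel}.
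\end{proof}

\subsection{Cohomological induction}
By a \emph{standard module} we mean a product of twisted tempered representations with weakly increasing exponents. It is determined by its Langlands parameter. It has a unique irreducible submodule, which occurs in it only once.

By Lem.\,\ref{lem:type}, the infinitesimal character of $\pi_\infty$ is made of disjoint strings $\{\kappa+\nu_i\}_i$ of consecutive entries. The roots within the strings are those of $\fl$. Let $\mathfrak q=\fl\oplus\fu$ be the $\theta$-stable parabolic subalgebra such that this infinitesimal character is positive on the roots of $\fu$. Put $s=\dim(\fu\cap\mathfrak k)$. A count of dimensions gives
$$
\dim(\fu\cap\fp)=\tfrac12\bigl(\dim G_\infty/K_\infty-\dim L/K_L\bigr)=q(\pi).
$$
The group $L$ acts on the line $(\cM^\vee)^{\fu}$ by a unitary character. Let $\xi$ be this character, twisted by sign characters of the real blocks so that the signs in (R2) below are the stated ones. For an $(\fl,K_L)$-module $Y$ of finite length with the infinitesimal character of $\C$, put
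$$
\cR(Y)=\cR_{\mathfrak q}^s(Y\otimes\xi).
$$
We are in the good range, where the following facts hold; see \cite[Thm.\,8.2.4]{Vo81} and \cite[Chaps.\,V, VI, VIII, XI]{KV95}.
\begin{enumerate}
\item[(R1)] The modules $\cR^j_{\mathfrak q}(Y\otimes\xi)$ vanish for $j\neq s$. The functor $\cR$ is exact, takes irreducible modules to irreducible modules, and commutes with Hermitian duals.
\item[(R2)] The functor $\cR$ takes the standard module with parameter $(\phi_b)_b$ to a standard module. The parameter of the latter at $v$ is a sum over the blocks $b$ above $v$. The summand is ${\rm Ind}_{W_\C}^{W_\R}(\phi_b\otimes(z/\bar z)^{\kappa_b})$ if $v$ is real and $b$ is complex, and $\phi_b\otimes\sigma_b$ otherwise.
\end{enumerate}
Since the strings are disjoint, the map on parameters in (R2) is injective. So $\cR$ preserves the multiplicities of composition factors. The module $Y_\Sigma$ is standard, with $\phi_b=\bigoplus_i|\cdot|^{\nu_i}$ for every $b$. Hence
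\begin{equation}\label{eq:std}
\cR(Y_\Sigma)\cong X_\Sigma,\qquad\cR(\C)\cong\pi_\infty .
\end{equation}
The second isomorphism is the familiar description of $\pi_\infty$ from \cite{Sp83,VZ84}. Statements (R1), (R2) and \eqref{eq:std} also hold with $m$ replaced by any smaller positive integer, as the strings remain disjoint.

We need the cohomology formula of Vogan and Zuckerman \cite[Thm.\,5.5]{VZ84} for complexes. Their argument applies.

\begin{lemma}\label{lem:VZ}
For a bounded complex $Y$ of modules as above, there is an isomorphism
$$
\mathbb H^{\bullet+q(\pi)}(\fg,K^\circ;\cR(Y)\otimes\cM)\ \cong\ \mathbb H^\bullet(\fl,K_L^\circ;Y)\otimes\C^c,
$$
natural in $Y$.
\end{lemma}

\begin{proof}
Put $Y'=Y\otimes\xi\otimes\wedge^{\rm top}\fu$, and let $\eta$ be a character of $K_\infty/K^\circ$. Cohomological induction is the derived functor, applied to $Y'$, of the right adjoint of the forgetful functor from $(\fg,K_\infty)$-modules to $(\mathfrak q,K_L)$-modules. By the vanishing in (R1), adjunction gives
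$$
{\rm RHom}_{\fg,K_\infty}\bigl(\cM^\vee\otimes\eta,\ \cR(Y)\bigr)[-s]\ \cong\ {\rm RHom}_{\fl,K_L}\bigl(C_\bullet(\fu,\cM^\vee)\otimes\eta,\ Y'\bigr).
$$
The chain complex $C_\bullet(\fu,\cM^\vee)$ consists of finite-dimensional semisimple $L$-modules, so it may be replaced by its homology. By Kostant's theorem, exactly one constituent of the homology has the infinitesimal character of $Y'$. It is $(\cM^\vee)^\fu\otimes\wedge^{\rm top}\fu$, in degree $\dim\fu=s+q(\pi)$. The other constituents contribute nothing, by Wigner's lemma. Thus
$$
\mathbb H^{\bullet+q(\pi)}(\fg,K_\infty;\cR(Y)\otimes\cM\otimes\eta)\cong\mathbb H^\bullet(\fl,K_L;Y\otimes\eta\eta_0)
$$
for a fixed character $\eta_0$ of $K_L/K_L^\circ$. Now sum over $\eta$. If $d$ is odd, then $K_L/K_L^\circ=K_\infty/K^\circ$. If $d$ is even, then $K_L$ is connected and there are $2^{r_1}$ equal summands.
\end{proof}

\subsection{Matching the submodules}
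For $i\in\Sigma$ and a block $b$, let $Y_{i,b}\subset Y_\Sigma$ consist of the functions that are left invariant under the subgroup $\GL_2\subset L_b$ in positions $i,i+1$. Then
\begin{equation}\label{eq:intersection}
Y_\Theta=\bigcap_{i\notin\Theta}\ \bigcap_b\ Y_{i,b}.
\end{equation}
For $\GL_2(\R)$, the functions on the projective line modulo the constants form the discrete series of weight two. For $\GL_2(\C)$ they form the tempered representation $(z/\bar z)^{1/2}\times(z/\bar z)^{-1/2}$. So $Y_\Sigma/Y_{i,b}$ is a standard module, in which the exponents $\nu_i$ and $\nu_{i+1}$ of the factor $b$ are replaced by their mean. Let $V_{i,b}$ be its irreducible submodule.

\begin{lemma}\label{lem:multone}
The module $V_{i,b}$ occurs exactly once in $Y_\Sigma$.
\end{lemma}

\begin{proof}
We must show that it does not occur in $Y_{i,b}$. Let $\alpha$ be the simple root joining the entries $\nu_i$ and $\nu_{i+1}$ in the factor $b$; if $b$ is complex, take either of the two such roots. Induce the finite-dimensional representations of the Levi subgroup containing our $\GL_2$. This places $Y_{i,b}$ in a coherent family, which vanishes on the wall of $\alpha$ by Weyl's character formula. Translation to the wall is exact, so it kills every composition factor of $Y_{i,b}$. In other words, $\alpha$ lies in the Borho--Jantzen--Duflo invariant of each of them.

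For the Langlands parameter of $V_{i,b}$, the root $\alpha$ is noncompact imaginary if $b$ is real. If $b$ is complex, $\alpha$ is a complex root and $\theta\alpha$ is positive. In both cases $\alpha$ does not lie in this invariant, by \cite[Thm.\,8.5.18]{Vo81}.
\end{proof}

\begin{lemma}\label{lem:match}
The isomorphism \eqref{eq:std} carries $\cR(Y_\Theta)$ onto $X_\Theta$, for every $\Theta\subset\Sigma$.
\end{lemma}

\begin{proof}
Fix $i$ and put $U=\tau_\infty|\cdot|^{\nu_i}\times\tau_\infty|\cdot|^{\nu_{i+1}}$. Apply \eqref{eq:std} with $m=2$, and twist. The submodules $Y_{1,b}$ give submodules $U_b\subset U$. By (R2), $U/U_b$ is a standard module with exponents in $[\nu_i,\nu_{i+1}]$. Let $X_{i,b}\subset X_\Sigma$ be obtained by replacing $U$ with $U_b$ in the product that defines $X_\Sigma$. Then $X_\Sigma/X_{i,b}$ is a standard module. By (R2) it has the same parameter as $\cR(Y_\Sigma/Y_{i,b})$.

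Both $X_\Sigma/X_{i,b}$ and $X_\Sigma/\cR(Y_{i,b})$ therefore have the irreducible socle $V=\cR(V_{i,b})$. By Lem.\,\ref{lem:multone}, $V$ occurs once in $X_\Sigma$. A submodule $X'$ such that $X_\Sigma/X'$ has socle $V$ is then unique. Indeed, $V$ does not occur in $X'$, while it occurs in every submodule not contained in $X'$. So $X'$ is the largest submodule in which $V$ does not occur. We conclude that $X_{i,b}=\cR(Y_{i,b})$.

Exact functors preserve finite intersections. So \eqref{eq:intersection} gives
$$
\cR(Y_\Theta)=\bigcap_{i\notin\Theta}\ \bigcap_b\ X_{i,b}.
$$
For $\Theta=\emptyset$ this says that $\Speh(\tau,m)_\infty$ is the intersection of all the $X_{i,b}$. Apply this last statement to each factor $\GL_{dm_j}$ of $M_\Theta$, and induce. It follows that the displayed intersection is $X_\Theta$.
\end{proof}

\subsection{Proof of Thm.\,\ref{thm:local}}
Lem.\,\ref{lem:VZ} for $Y=\C$ gives $H^{\bullet+q(\pi)}(\pi_\infty)\cong\Lambda^\bullet\otimes\C^c$. By Lem.\,\ref{lem:match}, the inclusion $\pi_\infty\subset X_i$ is the image under $\cR$ of $\C\subset Y_{\{i\}}$. Naturality, \eqref{eq:qis} and Lem.\,\ref{lem:kernel} then identify $\sJ(\pi)$ with $J\otimes\C^c$.

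By (R1), $X_i^+\cong\cR(Y_i^+)$. The map $X_i^+\to\pi_\infty$ is unique up to a scalar, so it is a multiple of the image under $\cR$ of $Y_i^+\to\C$. By Lem.\,\ref{lem:Y}, $\sN(\pi)$ corresponds to $J^\perp\otimes\C^c$. This proves (i).

By Lem.\,\ref{lem:match}, the complex \eqref{eq:tot} computes $\mathbb H^\bullet(\fg,K^\circ;\cR(Y^\bullet)\otimes\cM)$. Apply Lem.\,\ref{lem:VZ} to the morphism $Y^\bullet\to\C$. By Lem.\,\ref{lem:Y}, the image of the cohomology of ${\rm Tot}^\bullet$ in $H^\bullet(\pi_\infty)$ is $\sJ(\pi)$. So every $\omega\in\sJ(\pi)$ is cohomologous to the $\emptyset$-component of a cocycle. Since $\dd=0$ on $C^\bullet(\pi_\infty)$, it is equal to that component. This proves (ii). \qed

\end{document}
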